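\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\muCZ}{\mu_{\operatorname{CZ}}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\p}{\partial}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\numberwithin{equation}{section}

\title[Giroux Forms and Holomorphic Open Books]{Every Giroux Form
Admits a Holomorphic Open Book}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any open book decomposition of a closed $3$--manifold and any Giroux
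form for it, we construct a compatible almost complex structure on the
symplectization for which the pages, after an isotopy, lift to a smooth
$\RR$--invariant family of embedded finite energy holomorphic curves.
The genus is arbitrary, the contact form is left unchanged and may be
degenerate, and no harmonic term is added to the Cauchy--Riemann equation.
This removes both the planarity hypothesis and the special choice of
contact form from a theorem of Wendl.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is about making the pages of an open book holomorphic when
both the open book and the contact form are given in advance.
Let $M$ be a closed connected oriented $3$--manifold, and write
$S^1=\RR/2\pi\ZZ$ and $\TT=\RR/\ZZ$. An \emph{open book decomposition}
consists of a nonempty link $B$, the \emph{binding}, and a fibration
$$
\phi_0 : M\setminus B\to S^1
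$$
such that near each component of $B$ there are positively oriented
coordinates $(t,z)\in\TT\times\CC$ with $B=\{z=0\}$ and $\phi_0=\arg z$.
Its fibers are the \emph{pages}. A positive contact form $\lambda$, with
kernel $\xi$ and Reeb vector field $X$, is a \emph{Giroux form} if
$\lambda(\p_t)>0$ along $B$ and $d\lambda$ is positive on the pages.
The second condition means that $X\phi_0>0$, and it forces $B$ to consist of
closed Reeb orbits.

Let $a$ be the first coordinate on $\RR\times M$. An $\RR$--invariant almost
complex structure $J$ is \emph{compatible with $\lambda$} if $J\p_a=X$,
$J\xi=\xi$, and $d\lambda(\cdot,J\cdot)$ is a metric on~$\xi$.
A punctured $J$--holomorphic curve has \emph{finite energy} if the integrals of
$d(\chi(a)\lambda)$ over it are bounded as $\chi$ ranges over the nondecreasing
functions $\RR\to[0,1]$. If such a curve projects to an immersed surface
in $M$, then that surface is transverse to~$X$. Transversality to the Reeb
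vector field is therefore necessary for the pages of an open book to lift to
holomorphic curves. We show that up to isotopy it is also sufficient.

\begin{mainthm}
Let $\phi_0:M\setminus B\to S^1$ be an open book decomposition with pages
of any genus, and let $\lambda$ be any Giroux form for it. Then there exist
an almost complex structure $J$ on $\RR\times M$ compatible with $\lambda$,
a fibration $\phi:M\setminus B\to S^1$ isotopic to $\phi_0$ with $X\phi>0$,
and a smooth function $a:M\setminus B\to\RR$, such that the surfaces
$$
\{(a(x)+\sigma,x)\ |\ \phi(x)=\tau\},\qquad(\sigma,\tau)\in\RR\times S^1,
$$
are embedded finite energy $J$--holomorphic curves. Each of them has one
puncture for every component of $B$, and is positively asymptotic there to
that component, simply covered.
\end{mainthm}

\begin{remark}
\label{remark:index}
Suppose the binding orbits are nondegenerate and the pages have genus~$g$.
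The vector $\p_a$ trivializes the normal bundle of each curve compatibly with
the page framing, so the index formula in \cite[\S3]{Wendl} gives the index
$$
2-2g+\sum_{\gamma\subset B}\bigl(\muCZ(\gamma)-1\bigr),
$$
where $\muCZ$ is computed in that framing. The Giroux forms constructed in
\cite{Wendl} have $\muCZ(\gamma)=1$. Hence the main theorem of that paper holds
in every genus, with index $2-2g$ in place of~$2$. The same forms show that
$J$ cannot be prescribed, or even required to be generic, when $g>0$: for
generic $J$, every simple curve other than an orbit cylinder has positive
index \cite{Dragnev}.
\end{remark}

\begin{remark}
We assume nothing about the linearized flow along~$B$. For example, $\lambda$
may equal $(1-|z|^4)\,dt+|z|^2\,d\arg z$ near $B$, in which case the return time
to a page is unbounded, and degeneracy of infinite order is also allowed.
In this generality we claim no rate of convergence at the punctures, and the
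new pages need not extend smoothly to their boundary. Accordingly,
an isotopy of fibrations means one induced by a smooth isotopy of $M\setminus B$.
\end{remark}

Holomorphic open books first appeared in the work of Hofer, Wysocki and Zehnder
\cite{HWZ} on the tight $3$--sphere. For a planar open book and a specially
chosen Giroux form, a construction was outlined by Abbas, Cieliebak and Hofer
\cite{ACH}, and existence was proved by Wendl \cite{Wendl}. Still in the planar
case, Hryniewicz, Salom\~ao and Wysocki \cite{HSW} deformed Wendl's curves to a
given contact form, assuming a linking condition and positivity of the indices
$\muCZ(\gamma)$. In higher genus two substitutes have been used. One replaces the
contact form by a stable Hamiltonian structure, as in \cite{Wendl} and, for
spinal open books, \cite{LVW}. The other, proposed by Hofer \cite{Hofer}, adds a
harmonic $1$--form to the Cauchy--Riemann equation. Abbas \cite{Abbas}
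constructed open books solving that equation for a special Giroux form; see
also \cite{vonBergmann}. The theorem above needs neither substitute.

Our approach is to treat $J$ as the unknown. A surface transverse to $X$ lifts
to a holomorphic curve for some $J$ precisely when $\lambda$ restricts to it as
$-da\circ j$, for a function $a$ and a complex structure~$j$. Away from the
binding this is a soft condition, which we achieve by pushing the pages along the
Reeb flow. At the binding $J$ must extend smoothly, so there we fix $J$ first and
solve the Cauchy--Riemann equation.

To state the two steps, let $\gamma\subset B$ be an orbit of period~$T_\gamma$.
A \emph{holomorphic end} at $\gamma$ consists of a compatible $J$ over a
neighborhood of $\gamma$, coordinates $(t,z)$ there with $\gamma=\{z=0\}$ and
$X=\p_t/T_\gamma$ along $\gamma$, and a smooth family of maps
$\eta^c:[0,\infty)\times\TT\to\CC$, $c\in S^1$, such that
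\begin{enumerate}
\item $\eta^c(s,t)$ and all its derivatives in $(s,t)$ tend to zero uniformly
as $s\to\infty$,
\item the surfaces $(s,t)\mapsto(T_\gamma s,t,\eta^c(s,t))$ have
$J$--invariant tangent planes,
\item $(s,t,c)\mapsto(t,\eta^c(s,t))$ is a diffeomorphism onto
$U\setminus\gamma$, for some closed neighborhood $U$ of~$\gamma$.
\end{enumerate}
A fibration $\phi:M\setminus B\to S^1$ is \emph{holomorphic near $B$} if each
component of $B$ has a holomorphic end on which $\phi=c$.

\begin{prop}
\label{prop:interior}
Suppose $\phi$ is holomorphic near $B$ and $X\phi>0$. Then there are a compactly
supported function $F$ on $M\setminus B$ with $1+XF>0$, a smooth function $a$ on
$M\setminus B$, and a smooth family of positively oriented complex structures $j$
on the pages, such that
$$
\lambda+dF=-da\circ j\qquad\text{on every page,}
$$
and $a-T_\gamma s$ is constant near each $\gamma\subset B$.
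\end{prop}

We prove this in \S\ref{sec:Stein}. The inequality $1+XF>0$ keeps the displaced
pages disjoint, and it is the main difficulty.

\begin{prop}
\label{prop:binding}
For every Giroux form of $\phi_0$, there is a fibration $\phi$ isotopic to
$\phi_0$ which is holomorphic near $B$ and satisfies $X\phi>0$.
\end{prop}

The holomorphic ends are constructed in \S\ref{sec:ends}. In \S\ref{sec:FEF} we
attach them to the given open book and deduce the main theorem.

\section{Stein structures on the pages}
\label{sec:Stein}

Let $W$ be a compact connected oriented surface with boundary. A
\emph{Liouville form} on $W$ is a $1$--form $\beta$ with $d\beta>0$ whose
Liouville field $Z$, defined by $\iota_Zd\beta=\beta$, points outward along
$\p W$. The last condition is equivalent to $\beta>0$ on $\p W$. Note that
$\beta(Z)=0$. The \emph{skeleton} is the compact set of points whose forward
$Z$--orbit never leaves~$W$.

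A \emph{potential} for $\beta$ on an open set is a function $a$ such that
$$
\beta=-da\circ j
$$
for some smooth, positively oriented complex structure~$j$. A potential satisfies
$Za=d\beta(Z,jZ)>0$ wherever $Z\neq0$. Conversely, since
$da\wedge\beta=(Za)\,d\beta$, any function is a potential on the set where $Za>0$,
and there it determines $j$ uniquely and smoothly.

We call $\beta$ \emph{Stein} if it has a potential near its skeleton, and we
regard the germ of this potential as part of the data. A \emph{Stein family} is a
smooth family of Liouville forms together with $a$ and $j$ that are smooth near
the union of the skeleta. This is a variant of the strongly Weinstein condition
for open books in \cite{BCHH}.

\begin{lemma}
\label{lemma:extend}
Let $Y$ be a bundle of compact surfaces over a point or a circle, carrying a Stein
family, and let $a_1$ be a function near $\p Y$ with $Za_1>0$. Then there is a
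fiberwise potential on all of $Y$ which has the given germ along the skeleta and
differs from $a_1$ by a constant near~$\p Y$.
\end{lemma}

\begin{proof}
The flow of $Z$ identifies the complement of the skeleta with
$(-\infty,0]\times\p Y$, so that $Z=\p_r$. Extend $a_1$ to this set with
$\p_ra_1>0$. The given potential $a_0$ is defined for $r\le r_0$, for some
$r_0<0$. Let $\chi(r)$ decrease from $1$ to $0$ on $[r_0-1,r_0]$. Then
$a=\chi a_0+(1-\chi)(a_1+C)$ satisfies $\p_ra>0$ if $C$ is large.
\end{proof}

In the next two lemmas, compact support means compact support in the interior
of~$W$.

\begin{lemma}
\label{lemma:connect}
Let $\beta$ be a Liouville form, and let $f_0,f_1$ be compactly supported functions
such that $\beta+df_0$ and $\beta+df_1$ are Stein. Then these are the endpoints of a
Stein family $\beta+df_r$, $r\in[0,1]$, with the $f_r$ supported in a common compact set.
\end{lemma}

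\begin{proof}
Extend the two potentials over $W$ by Lemma~\ref{lemma:extend}, and join their
complex structures by a path~$j_r$. By Stokes' theorem the Neumann problem
$$
-d(da_r\circ j_r)=d\beta,\qquad -da_r\circ j_r=\beta\ \text{ on }T\p W
$$
is solvable, uniquely up to a constant. We may thus choose $a_r$ smooth in $r$ and
equal to the given potentials for $r=0,1$.

Put $\beta_r=-da_r\circ j_r$. The closed form $\beta_r-\beta$ defines a class in
$H^1(W,\p W)$, which vanishes for $r=0,1$. Represent it by a compactly supported
closed form $\alpha_r$ that depends linearly on the class, and let $\psi_r$ be the
time one flow of the vector field $V_r$ with $\iota_{V_r}d\beta=-\alpha_r$.
By Cartan's formula, $\psi_r^*\beta_r-\beta_r+\alpha_r$ is the differential of a
compactly supported function. Hence $\psi_r^*\beta_r=\beta+df_r$ for a unique $f_r$
vanishing on $\p W$. This path has the required endpoints, and it has potentials
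$a_r\circ\psi_r$.

Finally, multiply $f_r$ by a cutoff function of the normal coordinate in a thin collar
of~$\p W$. On each circle parallel to the boundary, the new form is a convex combination
of the positive forms $\beta$ and $\beta+df_r$. So the skeleta do not change.
\end{proof}

We next make a single Liouville form Stein by a perturbation that, up to a small error,
only slows down its Liouville field. Closed orbits are broken by creating pairs of zeros,
a device familiar from convex surface theory \cite{Giroux}.

\begin{lemma}
\label{lemma:slow}
Let $\beta$ be a Liouville form and $\epsilon>0$, and fix a metric on~$W$. There are a
smooth compactly supported function $f$ and a function $\mu:W\to[0,1]$ such that
$\beta+df$ is Stein and
$$
|f|\le\epsilon,\qquad|df+\mu\beta|\le\epsilon.
$$
\end{lemma}

\begin{proof}
We are free to add to $\beta$ the differential of a $C^1$--small, compactly supported
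function. We do so three times.

First, we use Peixoto's theorem that on a closed orientable surface the Morse--Smale
vector fields are $C^\infty$--dense and $C^1$--open \cite[Chapter~4]{PdM}. Extending $Z$ to
a closed surface, we find a $C^\infty$--close field $Z'$, equal to $Z$ near $\p W$, which
is Morse--Smale in~$W$. That is, it has finitely many zeros and closed orbits, all hyperbolic,
no other limit sets, and no saddle connections. The Liouville field of
$\beta'=\iota_{Z'}d\beta$ is a positive multiple of~$Z'$. Moser's argument for the linear
path from $\beta$ to $\beta'$ gives a diffeomorphism pulling $\beta'$ back to $\beta$ plus the
differential of a $C^\infty$--small compactly supported function. So we may assume that $Z$ is
Morse--Smale. Since $Z$ expands area, its zeros are sources or saddles, and its closed orbits
are repelling.

Second, a saddle has Darboux coordinates in which
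$$
\beta=b\,x\,dy-(1-b)\,y\,dx+dG,
$$
where $b$ is a constant and $G$ vanishes to third order. Cutting off $G$ near the origin
changes $Z$ by a $C^1$--small amount. Where $G=0$, the function
$\frac12(bx^2+(1-b)y^2)$ is a potential for the standard complex structure.

Third, a source has Darboux coordinates in which $\beta$ is positive on all small circles
about the origin; these come from a quadratic Lyapunov function for the linearization.
Write $\beta$ as above with $b=\frac12$ and $G$ vanishing to second order, and multiply $G$
by a radial cutoff that vanishes near the origin. The change in $G$ is $C^1$--small, and by
convexity the form stays positive on the circles. We again have a potential near the origin.

Now consider a closed orbit. Choose coordinates $(p,q)$ near it, with $q$ periodic, such that
$d\beta=dp\wedge dq$, the orbit is $\{p=0\}$, and $Z=\p_q$ along it. Then
$$
\beta=p\,dq-dp+dG,\qquad G=O(p^2).
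$$
For small $\delta>0$, choose functions $\kappa(p)$ and $\chi(p)$ supported in $|p|<\delta$,
with $\kappa=p$ and $\chi=1$ near $0$, and
$$
|\kappa|\le|p|,\qquad-\delta\le\kappa'\le1,\qquad0\le\chi\le1,\qquad|\chi'|\le2/\delta.
$$
Choose also a function $\nu(q)$ of mean zero and $C^2$--norm at most $\delta$, with exactly two
zeros, near each of which it is affine. Set
$$
f=\kappa(p)\,(1+\nu(q))-\chi(p)\,G .
$$
Then $f=O(\delta)$ and $df+\mu\beta=O(\delta)$, where $\mu=\max(\kappa',0)$. The derivative of
$p$ along the new Liouville field is
$$
(\beta+df)(\p_q)=p+\kappa\nu'+(1-\chi)\,\p_qG,
$$
which has the sign of $p$ for $|p|\le\delta$. Near $p=0$ we have
$\beta+df=(1+\nu')p\,dq+\nu\,dp$, and we claim that
$$
a=\tfrac12(1+\nu')p^2-\textstyle\int\nu\,dq
$$
is a potential there. Near the two zeros this holds with $j\p_p=\p_q$. Elsewhere, the derivative
of $a$ along the Liouville field is $(1+\nu')^2p^2+\nu^2-\frac12\nu\nu''p^2>0$.

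Do this for every closed orbit. Let $A$ be a union of small disks about the original sources and
thin annuli about the former closed orbits, chosen so that we have a potential on $A$ and the flow
exits along~$\p A$. Outside the interior of $A$, the skeleton consists of finitely many disjoint arcs
with endpoints on $\p A$, each formed by a saddle and its two stable separatrices. Add a large constant
to the potential at each of these saddles, and interpolate monotonically in flow boxes around the
separatrices. This gives a potential near the whole skeleton.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interior}]
Let $\beta_\tau$ be the restriction of $\lambda$ to the page $P_\tau=\phi^{-1}(\tau)$. The Liouville
fields of these forms make up a vector field $Z$ on $M\setminus B$, with flow~$\Phi_Z^T$.
Since $da\circ J=-\lambda$ on the symplectization, $T_\gamma s$ is a potential on each end, and so $Zs>0$.
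Let $Y^k$ be the compact set obtained from $M\setminus B$ by removing $\{s>k\}$, and put
$W^k_\tau=P_\tau\cap Y^k$. For compactly supported $f$, we call $\beta_\tau+df$ Stein if it is Stein on
$W^k_\tau$ for large~$k$. All our functions will be supported in~$Y^7$. If $df$ is small on $\{s\ge k\}$,
then $s$ still increases along the Liouville field there, and the skeleton lies in~$W^k_\tau$.

The construction depends on a large number $T$ and a small number $\epsilon=2\pi/n$, chosen in this order.
Constants $C$, and those implicit in $O(\cdot)$, are independent of both; $C_T$ may depend on~$T$.
Put $h=1/X\phi$ and $\tau_l=l\epsilon$ for $l\in\ZZ/n\ZZ$.

For each $\tau^*$, flowing $W^6_{\tau^*}$ along $X$ gives a chart in which
$\lambda=d\theta+\beta_{\tau^*}$. The pages with $|\tau-\tau^*|\le\epsilon$ appear in it as graphs
$\theta=k_\tau$, with $\|k_\tau\|_{C^1}\le C\epsilon$ and $\p_\tau k_\tau=h$. We use such charts to
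identify nearby pages. Then $\beta_\tau=\beta_{\tau^*}+dk_\tau$, and a function $F$ on $M\setminus B$
becomes a family $F_\tau$ satisfying
\begin{equation}
\label{eqn:speed}
\p_\tau(k_\tau+F_\tau)=h\,(1+XF).
\end{equation}

\step{Step 1: short Stein families.}
Apply Lemma~\ref{lemma:slow} on $W^1_{\tau_l}$ to get a function~$f$. In the chart at $\tau_l$, set
$$
f^l_\tau=\chi(s)\,(f-k_\tau)\qquad\text{for }|\tau-\tau_l|\le\epsilon,
$$
where $\chi$ equals $1$ on $Y^2$ and is supported in the interior of~$Y^3$. On $W^2_\tau$ the form
$\beta_\tau+df^l_\tau$ equals $\beta_{\tau_l}+df$, while $df^l_\tau=O(\epsilon)$ for $s\ge\frac32$.
So these forms are a Stein family. Moreover,
\begin{equation}
\label{eqn:slow}
|f^l|\le C\epsilon,\qquad|df^l_\tau+\mu\beta_\tau|\le C\epsilon,\qquad|Xf^l|\le C
\end{equation}
for some function $\mu$ with values in $[0,1]$.

\step{Step 2: dilation.}
For $f$ supported in the interior of $Y^3$, define $D^Tf=e^{-T}f\circ\Phi_Z^T$ on $\Phi_Z^{-T}(Y^3)$,
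and extend it by zero. On that set,
$$
\beta_\tau+d(D^Tf)=e^{-T}(\Phi_Z^T)^*(\beta_\tau+df).
$$
Thus $D^T$ carries Stein families to Stein families, replacing a potential $a$ by $e^{-T}a\circ\Phi_Z^T$.

We claim that $F^l:=D^Tf^l$ satisfies $1+XF^l\ge m/2$, where $m=\min_{Y^3}h/\max_{Y^3}h$.
Evaluating on $X$ and on vectors tangent to the pages shows that
$\mathcal L_Z\lambda=\iota_Zd\lambda=\lambda-h\,d\phi$. Hence
$$
e^{-T}(\Phi_Z^T)^*\lambda=\lambda-H\,d\phi,\qquad H=\int_0^Te^{-r}\,h\circ\Phi_Z^r\,dr .
$$
Let $x$ be a point with $y=\Phi_Z^T(x)\in Y^3$. Since $\Phi_Z^T$ preserves $\phi$,
$$
d\Phi_Z^T(X(x))=\frac{h(y)}{h(x)}\,X(y)+V,
$$
where $V$ is tangent to the page and $|V|\le C_T$. Applying $\lambda$ gives
$e^{-T}\lambda(V)=1-H(x)/h(x)+O(e^{-T})$. By \eqref{eqn:slow},
\begin{align*}
1+XF^l(x)&=1+e^{-T}df^l(V)+O(e^{-T})\\
&=1-\mu(y)+\mu(y)\,\frac{H(x)}{h(x)}+O(e^{-T})+O(C_T\epsilon).
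\end{align*}
Since $H/h\ge(1-e^{-T})m$, the claim holds for large $T$ and small~$\epsilon$.

\step{Step 3: transitions.}
Let $\tau^*=\tau_l+\epsilon/2$. We join $F^l$ to $F^{l+1}$ on the single page $P_{\tau^*}$ by a path $G_r$,
such that $\beta_{\tau^*}+dG_r$ is a Stein family and
\begin{equation}
\label{eqn:length}
\int\max|\p_rG_r|\,dr\le Ce^{-T}\epsilon .
\end{equation}
Because $\beta(Z)=0$, the bounds \eqref{eqn:slow} give $|Zf^l|\le C\epsilon$. Therefore
$$
|\p_R(D^Rf^l)|=e^{-R}\,|Zf^l-f^l|\circ\Phi_Z^R\le Ce^{-R}\epsilon,
$$
and likewise for~$f^{l+1}$. Choose any path from $f^l$ to $f^{l+1}$ on $W^3_{\tau^*}$ as in
Lemma~\ref{lemma:connect}. Applying $D^{T'}$ multiplies its length, measured as in \eqref{eqn:length},
by~$e^{-T'}$. Take $T'>T$ so large that the result has length at most $e^{-T}\epsilon$. Now let $G_r$ follow
$D^Rf^l$ as $R$ increases from $T$ to $T'$, then the dilated path, and then $D^Rf^{l+1}$ as $R$ decreases to~$T$.
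Here and below, paths are made stationary near the points where they are joined, so that the concatenation and
its potentials are smooth.

\step{Step 4: assembly.}
Work in the chart at~$\tau^*$. Concatenate the three paths
$$
k_\tau+F^l_\tau\quad(\tau_l\le\tau\le\tau^*),\qquad G_r,\qquad
k_\tau+F^{l+1}_\tau\quad(\tau^*\le\tau\le\tau_{l+1})
$$
to form a path $g_r$, $r\in[\tau_l,\tau_{l+1}]$, parametrized so that $r=\tau$ near the two endpoints.
The forms $\beta_{\tau^*}+dg_r$ are a Stein family. By \eqref{eqn:speed}, Step~2 and \eqref{eqn:length}, we have
$\p_rg_r\ge\varrho(r)$ for a continuous function $\varrho$ which is positive near the endpoints and satisfies
$$
\int\varrho\,dr\ge\Bigl(\frac m2\min_{Y^7}h-Ce^{-T}\Bigr)\epsilon,\qquad\int|\varrho|\,dr\le C\epsilon .
$$
For large $T$ the first integral is positive. There is then a smooth function $\nu(r)$, vanishing near the
endpoints, with $\nu'+\varrho>0$. Any such function satisfies $|\nu|\le C\epsilon$.

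Let $\chi$ be a cutoff function on $W^6_{\tau^*}$ that equals $1$ on $W^5_{\tau^*}$ and vanishes near the boundary.
Define $F$ on the pages $P_r$, $r\in[\tau_l,\tau_{l+1}]$, by
$$
k_r+F_r=\chi\,(g_r+\nu(r))+(1-\chi)\,k_r ,
$$
and by $F=0$ outside the chart. The right hand side has positive $r$--derivative, so $1+XF>0$.
On $W^5_{\tau^*}$ we have $\beta_r+dF_r=\beta_{\tau^*}+dg_r$, and for $s\ge4$ we have $dF_r=O(\epsilon)$.
Hence the forms $\beta_r+dF_r$ are a Stein family.

On both sides of $P_{\tau_l}$ the function $F$ agrees with $F^l$, and the potentials agree as well.
We thus obtain a Stein family over all of~$S^1$. Lemma~\ref{lemma:extend}, applied on $Y^7$ with
$a_1=T_\gamma s$, completes the proof.
\end{proof}

\section{Holomorphic ends}
\label{sec:ends}

Fix a component $\gamma\subset B$, with coordinates $(t,z)$, $z=x+iy$, in which $\phi_0=\arg z$.
Dividing $\lambda$ and $a$ by $T_\gamma$, we may assume $T_\gamma=1$. After reparametrizing $t$ and
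multiplying $z$ by a positive function of $t$, we have $X=\p_t$ and $d\lambda=dx\wedge dy$ along~$\gamma$. Then
$$
dz(X)=i\Sigma(t)z+O(|z|^2)
$$
for a loop $\Sigma$ of symmetric real $2\times2$ matrices, and $X\phi_0>0$ implies $\Sigma\ge0$.
We call $\gamma$ \emph{twisting} if the matrices $\Sigma(t)$ have no common null vector.
A common null vector is a constant solution of the linearized flow, so nondegenerate orbits are twisting.

Let $\Pi:TM\to\xi$ be the projection along~$X$. Given a loop $J_0(t)$ of positively oriented complex
structures on $\RR^2$, define $J$ on $\xi$ near $\gamma$ by $dz\circ J=J_0\circ dz$. Consider a surface
$u(s,t)=(s,\ell(s,t))$, where $\ell=(t,\eta(s,t))$, and denote partial derivatives by subscripts.
Comparing the $\p_a$ and $X$ components shows that $Ju_t$ is tangent to the surface if and only if it equals
$-\lambda(\ell_t)u_s+\lambda(\ell_s)u_t$. So the surface is holomorphic if and only if
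\begin{equation}
\label{eqn:CR}
\lambda(\ell_t)\,\ell_s-\lambda(\ell_s)\,\ell_t+J\Pi\ell_t=0 .
\end{equation}
This is an equation in $\xi$, so it is equivalent to its image under $dz$, which is linear in~$\eta_s$.
For small $\eta$ and $\eta_t$ it takes the form
\begin{equation}
\label{eqn:flow}
\begin{split}
\eta_s=\fF(\eta)&:=-E(t,\eta,\eta_t)\,J_0\,dz(\Pi\ell_t)\\
&\phantom{:}=-J_0(\eta_t-i\Sigma\eta)+O(|\eta|^2+|\eta_t|^2),
\end{split}
\end{equation}
where $E$ is a smooth matrix valued function and $E(t,0,0)$ is the identity.

For $\zeta:\RR\times\TT\to\CC$, let $|\zeta|_{k,s}$ be the $C^{k,1/2}$--norm on $[s-1,s+1]\times\TT$.
For a positive weight $\varpi(s)$, let $C^k_\varpi$ be the Banach space with norm
$\|\zeta\|_{k,\varpi}=\sup_s|\zeta|_{k,s}/\varpi(s)$. A bar will always denote the mean over~$\TT$.
We use two standard linear facts, which follow from expansion in eigenfunctions and the Schauder estimates.
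\begin{itemize}
\item[(L1)] The operator $\p_s+J_0\p_t:C^1_\varpi\to C^0_\varpi$ is invertible for $\varpi=e^{-\delta s}$,
provided $\delta$ is not in the discrete spectrum of the self-adjoint operator $J_0\p_t$.
\item[(L2)] On functions with $\bar\zeta\equiv0$, the operator $\bD=\p_s+i\p_t:C^1_\varpi\to C^0_\varpi$
is invertible whenever $\log\varpi$ is $1$--Lipschitz, and its inverse is bounded independently of~$\varpi$.
(The nonzero eigenvalues of $i\p_t$ have absolute value at least~$2\pi$.)
\end{itemize}

\begin{lemma}
\label{lemma:twisting}
If $\gamma$ is twisting, it has a holomorphic end on which the function $\phi_1:=c$ satisfies
$\inf X\phi_1>0$, and $\phi_1-\phi_0$ lifts to a bounded real function.
\end{lemma}

\begin{proof}
We first make $\Sigma$ positive definite; a similar normalization is used in \cite{LiuSalomao}.
Let $\Psi(t)$ be the fundamental solution of $\dot z=i\Sigma z$. The matrix
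$R=\int_0^1\Psi^T\Sigma\Psi\,dt$ is positive definite. Indeed, if $\langle Rz,z\rangle=0$, then
$\Sigma\Psi z\equiv0$, so $\Psi z$ is constant and $z$ is a common null vector.

The derivative of $\Psi(1)$ with respect to $\Sigma$, in the direction of a symmetric loop $P$, is
$\Psi(1)\,i\int_0^1\Psi^TP\Psi\,dt$. This derivative is surjective. Choose a positive definite loop $P$ with
$\int_0^1\Psi^TP\Psi\,dt=R$. One can take a small multiple of the identity plus
$\chi(t)(\Psi^T)^{-1}R'\Psi^{-1}$, with $\chi$ a bump function in $(0,1)$ of integral one and $R'$ close to~$R$.
Then $P-\Sigma$ lies in the kernel of the derivative. The implicit function theorem gives loops
$$
\Sigma_r=(1-r)\Sigma+rP+O(r^2)
$$
that all have the same time one map, and they are positive definite for small $r>0$.

Fix such an $r$, and reparametrize time to obtain a positive definite loop $\widehat\Sigma$ of constant
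determinant $\kappa^2$, with $\kappa>0$. Its fundamental solution $\widehat\Psi$ is homotopic to $\Psi$ on $[0,1]$
with fixed endpoints. Thus $\widehat\Psi\Psi^{-1}$ is a smooth contractible loop, and we use it as a change of the
coordinate~$z$. This changes $\arg z$ by a bounded real function and replaces $\Sigma$ by~$\widehat\Sigma$.

Now $J_0:=i\widehat\Sigma/\kappa$ is a loop of positively oriented complex structures, and \eqref{eqn:flow} reads
$\eta_s+J_0\eta_t+\kappa\eta=O(|\eta|^2+|\eta_t|^2)$. The substitution $\eta=e^{-\kappa s}(e^{ic}+\zeta)$ turns this into
$$
\zeta_s+J_0\zeta_t=e^{-\kappa s}\,Q(t,e^{-\kappa s},e^{ic}+\zeta,\zeta_t)
$$
with $Q$ smooth. Multiply the right hand side by a cutoff function that is $0$ for $s\le s_0-1$ and $1$ for
$s\ge s_0$, and choose $\delta\in(0,\kappa)$ as in~(L1). On the unit ball of $C^1_\varpi$, the right hand side is then a
smooth map to $C^0_\varpi$ whose $C^1$--norm tends to zero as $s_0\to\infty$. For large $s_0$ the contraction principle
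gives a solution depending smoothly on~$c$. By elliptic regularity, all its derivatives are $O(e^{-\delta s})$.

Hence $\log\eta^c=-\kappa s+ic+O(e^{-\delta s})$, with all derivatives. After a shift in $s$, these maps form a
holomorphic end. Since $X\log z$ is bounded, we get $\phi_1=\arg z+o(1)$ and
$X\phi_1=\langle z,\widehat\Sigma z\rangle/|z|^2+o(1)$ as $z\to0$.
\end{proof}

For the rest of this section, suppose that $\gamma$ is not twisting. After a constant rotation of $z$, we have
$\Sigma=\diag(\sigma(t),0)$ with $\sigma\ge0$. Let $m_0(t)=\int_0^t(\sigma-\bar\sigma)$, and pass to the coordinates
$(Kx,(y-m_0(t)x)/K)$ for a large constant~$K$. After composing $\phi_0$ with a diffeomorphism of $S^1$, which can be
undone at the end, we have
\begin{equation}
\label{eqn:parabolic}
\Sigma=\diag(\sigma_0,0),\qquad\phi_0=\arg\bigl(x+i(y+m(t)x)\bigr),
\end{equation}
where $\sigma_0=\bar\sigma/K^2\ge0$ is constant and $m=m_0/K^2$. Note that $m\equiv0$ if $\sigma_0=0$.

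\begin{lemma}
\label{lemma:degenerate}
If $\gamma$ is not twisting, it has a holomorphic end on which $\phi_1:=c$ satisfies $X\phi_1>0$. Moreover, a punctured
neighborhood of $\gamma$ has smooth coordinates $(t,w)\in\TT\times\{0<|w|\le r_0\}$ such that $s$ and $\phi_1$ depend
only on $w$, and $z/w\to1$ uniformly as $w\to0$.
\end{lemma}

Exponential decay is no longer available. We use a finite dimensional reduction and exponentially weighted spaces,
following the method of center manifolds for elliptic equations on cylinders \cite{Mielke,VvG}. The geometric input is
that the Giroux condition forces the reduced action to have a strict maximum at~$\gamma$.

\begin{proof}
Take $J_0=i$, and let $\epsilon>0$ be a small absolute constant. Constants $C$, and those in $O(\cdot)$, are independent
of~$\epsilon$. Choose $K$ so large that $\sigma_0$ and $\|m\|_{C^1}$ are much smaller than~$\epsilon$. Then multiply the
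coordinate $z$ by a large constant. This preserves \eqref{eqn:parabolic} and makes all nonlinear terms as small as we like
on bounded sets. Using a cutoff function, we can therefore write
$$
\fF(\eta)=-i\eta_t+N(t,\eta,\eta_t)\qquad\text{for }|\eta|,|\eta_t|\le1,
$$
where $N$ is smooth and compactly supported, $\|N\|_{C^3}\le\epsilon$, and $N$ equals $-\Sigma\eta$ to first order at the
origin. We use this formula to define $\fF$ for all loops. We abbreviate the last term to $N(\eta)$ and write $N'(\eta)$ for
its linearization.

By \eqref{eqn:flow}, the same rescaling ensures that every loop $\ell=(t,\psi(t))$ with $|\psi|,|\psi_t|\le1$ satisfies
$\lambda(\ell_t)>0$ and
\begin{equation}
\label{eqn:velocity}
\Pi\ell_t=(0,i\fF(\psi))+O(\epsilon|\fF(\psi)|).
\end{equation}
The variation of $\int_\ell\lambda$ in a direction $\zeta$ is $\int d\lambda(\zeta,\Pi\ell_t)\,dt$. Hence a suitable positive
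constant multiple $\mathcal A(\psi)$ of $\int_\ell\lambda$ satisfies
\begin{equation}
\label{eqn:action}
d\mathcal A(\psi)\zeta=\int_\TT\bigl(\langle\zeta,\fF(\psi)\rangle+O(\epsilon|\zeta||\fF(\psi)|)\bigr)\,dt .
\end{equation}

\step{Step 1: linear estimates.}
On functions of $s$ alone, $\bD$ is $d/ds$. Together with (L2), this shows that $\bD:C^1_{e^s}\to C^0_{e^s}$ is invertible.
It also shows that
\begin{equation}
\label{eqn:linear}
\|\zeta-\bar\zeta(s_0)\|_{1,\varpi}\le C\|\bD\zeta\|_{0,\varpi}
\qquad\text{for }\varpi=e^{|s-s_0|},\ \zeta\in C^1_\varpi .
\end{equation}
Call $\zeta\in C^1_{e^{|s|}}$ \emph{slow} if $|\bD\zeta|_{0,s}\le C\epsilon|\zeta|_{1,s}$ for all~$s$.
For a slow function, \eqref{eqn:linear} implies
\begin{equation}
\label{eqn:cone}
|\zeta-\bar\zeta(s_0)|_{1,s}\le C\epsilon\,e^{|s-s_0|}\,|\bar\zeta(s_0)|\qquad\text{for all }s,s_0 .
\end{equation}
In particular, if $\zeta$ is slow and not identically zero, then neither $\zeta$ nor $\bar\zeta$ vanishes anywhere.

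\step{Step 2: the reduced action.}
For $w\in\CC$, the contraction principle in $C^1(\TT)$ gives a unique loop $\psi^w$ of mean $w$ with
$i\psi_t=N(\psi)-\overline{N(\psi)}$. Equivalently, $\fF(\psi^w)$ is a constant, which we call~$v(w)$.
These loops are smooth in $(w,t)$, and
$$
\psi^0=0,\quad v(0)=0,\quad|v|+|dv|=O(\epsilon),\quad
\p_w\psi^w=\operatorname{Id}+O(\epsilon)\ \text{ in }C^2(\TT).
$$
Put $A(w)=\mathcal A(\psi^w)$ for $|w|\le\frac12$. By \eqref{eqn:action},
\begin{equation}
\label{eqn:gradient}
\nabla A=v+O(\epsilon|v|).
\end{equation}

For $0<|w|\le\frac12$ we have $\psi^w=w+O(\epsilon|w|)$, so $d\phi_0$ integrates to zero along $\ell=(t,\psi^w)$.
Since $\ell_t=\lambda(\ell_t)X+\Pi\ell_t$ and $X\phi_0>0$, there is a point where $d\phi_0(\Pi\ell_t)<0$.
By \eqref{eqn:parabolic} and \eqref{eqn:velocity}, this gives the strict inequality
$$
\langle w,v(w)\rangle<C\epsilon\,|w|\,|v(w)| .
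$$
Thus for $w\ne0$, the vector $\nabla A(w)$ is neither zero nor a positive multiple of~$w$. It follows that $0$ is the only
critical point of $A$ on the disk $|w|\le\frac12$, and the only point of that disk where $A$ attains its maximum.

\step{Step 3: existence and convergence.}
Fix a smooth function $b(s)$ equal to $0$ for $s\le-1$ and to $1$ for $s\ge0$. For $|w|\le\frac12$, write $\psi=\psi^w$ and
$v=v(w)$, and consider the equation
\begin{equation}
\label{eqn:fixed}
\bD\zeta=N(\psi+\zeta)-N(\psi)+b(s)\,v
\end{equation}
on the closed set of all $\zeta\in C^1_{e^s}$ with $\sup_s|\nabla\zeta|_{0,s}\le1$. On this set the right hand side is
$C\epsilon$--Lipschitz as a map to $C^0_{e^s}$, and its unweighted norm is $O(\epsilon)$. By \eqref{eqn:linear}, composing it with
$\bD^{-1}$ gives a contraction of the set. Its fixed point $\zeta^w$ satisfies
$\|\zeta^w\|_{1,e^s}\le C|v|\le C\epsilon|w|$. The function $\eta=\eta^w:=\psi^w+\zeta^w$ solves
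$$
\eta_s=\fF(\eta)-(1-b)v .
$$
By the Schauder estimates it is smooth, with uniformly bounded derivatives of each positive order.

The function $\eta$ is slow: we have $\bD\eta=N(\eta)-(1-b)v$, and $\eta=w+O(\epsilon|w|)$ for $s\le2$.
So is $\zeta_1:=\fF(\eta)$. Indeed, $\zeta_1-v=\eta_s-bv$ lies in $C^1_{e^s}$ and satisfies $\bD(\zeta_1-v)=N'(\eta)\eta_s$, whence
\begin{equation}
\label{eqn:zeta1}
\|\zeta_1-v\|_{1,e^s}\le C\epsilon|v| .
\end{equation}
This gives the defining inequality for $s\le1$. For $s\ge1$ it holds because $\eta_s=\zeta_1$ on $\{s\ge0\}$.

Let $s\ge0$. By \eqref{eqn:cone}, $\fF(\eta(s,\cdot))$ differs from its mean $\bar\eta'(s)$ by $O(\epsilon|\bar\eta'(s)|)$.
Compare the loop $\eta(s,\cdot)$ with $\psi^{\bar\eta(s)}$, which has the same mean and on which $\fF$ is constant.
As $N$ is $C\epsilon$--Lipschitz, the two loops differ by $O(\epsilon|\bar\eta'(s)|)$ in $C^1(\TT)$. Consequently
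$\bar\eta'=v(\bar\eta)+O(\epsilon|v(\bar\eta)|)$, and \eqref{eqn:gradient} gives
$$
\frac{d}{ds}A(\bar\eta)\ge\tfrac12|\nabla A(\bar\eta)|^2
$$
as long as $|\bar\eta|\le\frac12$. Choose $r_*>0$ so that $A$ is larger on $\{|w|\le2r_*\}$ than anywhere on $\{|w|=\frac12\}$.
For $|w|\le r_*$, Step~2 now shows that $\bar\eta^w(s)$ stays in the disk of radius $\frac12$ and tends to zero as $s\to\infty$,
uniformly in~$w$. By \eqref{eqn:cone} we have $|\eta^w|,|\eta^w_t|\le1$ for $s\ge0$, so $\eta^w$ solves the original equation
\eqref{eqn:CR} there. It tends to zero uniformly, and by interpolation so do all its derivatives in $(s,t)$.

\step{Step 4: smooth dependence on $w$.}
For $0<\delta\le1$, let $\varpi_\delta=\min(e^s,e^{\delta s})$. For $|w|,|w'|<r_*$, consider
$$
L=\bD-\int_0^1N'\bigl((1-r)\eta^w+r\eta^{w'}\bigr)\,dr .
$$
As a small perturbation of $\bD$, this operator is invertible for the weight~$\varpi_1$. We claim that it is invertible for every
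$\varpi_\delta$, with bounds that depend on $\delta$ but not on $w,w'$.

The operator $\bD+\Sigma$ is invertible for~$\varpi_\delta$. On functions of mean zero this follows from (L2). On functions of $s$, the
inverse is $g\mapsto\int_{-\infty}^se^{-(s-s')\Sigma}g(s')\,ds'$, which is bounded because $\Sigma\ge0$. By Step~3, the coefficients of
$L$ converge uniformly to those of $\bD+\Sigma$ as $s\to\infty$. So for large $s_1$, the operator $L$ agrees on $\{s\ge s_1-1\}$ with an
operator $L_1$ that is invertible for both $\varpi_1$ and~$\varpi_\delta$. If $L\zeta=g$ with $\zeta\in C^1_{\varpi_1}$ and
$g\in C^0_{\varpi_\delta}$, and if $b_1(s)=b(s-s_1)$, then $L_1(b_1\zeta)=b_1g+b_1'\zeta\in C^0_{\varpi_\delta}$. The claim follows.

Subtracting the equations \eqref{eqn:fixed} for $w$ and $w'$ now shows that $w\mapsto\zeta^w$ is Lipschitz into every $C^1_{\varpi_\delta}$.
Let dots denote variations with respect to $w$, and let $\dot\zeta$ solve the formally differentiated equation
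\begin{equation}
\label{eqn:variation}
(\bD-N'(\eta))\,\dot\zeta=(N'(\eta)-N'(\psi))\,\dot\psi+b\,\dot v .
\end{equation}
For $\dot w=w'-w$, the operator on the left maps $\zeta^{w'}-\zeta^w-\dot\zeta$ to terms that are quadratic in the increments.
These are bounded by a multiple of $|w'-w|^2$ in $C^0_{\varpi_{2\delta}}$. As $\delta$ is arbitrary, $w\mapsto\zeta^w$ is
differentiable into every $C^1_{\varpi_\delta}$. Each higher formal derivative satisfies an equation with the same left hand side as
\eqref{eqn:variation} and a right hand side polynomial in the lower derivatives. The same argument therefore applies inductively.
By elliptic regularity, $\eta^w(s,t)$ is smooth in $(w,s,t)$.

\step{Step 5: the foliation.}
By Step~2, a level set of $A$ just below its maximum contains an embedded circle in $\{|w|<r_*\}$ that surrounds $0$, along which
$\nabla A$ points inward. Parametrize it counterclockwise as $w(c)$, $c\in S^1$, and put $\eta^c=\eta^{w(c)}$ and $\zeta_2=\p_c\eta^c$.
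From now on, dots denote derivatives in~$c$. By \eqref{eqn:zeta1} and \eqref{eqn:variation},
$$
|\zeta_1-v|_{1,s}\le C\epsilon|v|,\qquad|\zeta_2-\dot w|_{1,s}\le C\epsilon|\dot w|\qquad\text{for }s\le1 .
$$
By \eqref{eqn:gradient}, the angle from $\dot w$ to $v$ is $\pi/2+O(\epsilon)$. So on $\{s\le1\}$, every nontrivial real linear
combination of $\zeta_1$ and $\zeta_2$ agrees with a nonzero constant up to relative error $O(\epsilon)$. On $\{s\ge0\}$ it solves
$\bD\zeta=N'(\eta)\zeta$. Every such combination is therefore slow, and neither it nor its mean vanishes anywhere.

It follows that the maps
$$
(c,s)\mapsto\eta^c(s,t)\quad(t\text{ fixed}),\qquad(c,s)\mapsto\bar\eta^c(s)
$$
are orientation preserving local diffeomorphisms $S^1\times[0,\infty)\to\CC\setminus\{0\}$. They tend to zero as $s\to\infty$, and
their boundary loops wind once around zero. Over a small punctured disk each of them is thus a proper covering of degree one.
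After a shift in $s$ we obtain a holomorphic end, and $w:=\bar\eta^c(s)$ gives the required coordinates.

Since $\fF(\eta^c)$ does not vanish, neither does~$\Pi\ell_t$. Equation \eqref{eqn:CR} then gives
$\lambda(\ell_t)\,d\lambda(\ell_s,\ell_t)=d\lambda(\Pi\ell_t,J\Pi\ell_t)>0$. As the coordinates $(c,s,t)$ are positively oriented,
this means $X\phi_1>0$.

Finally, take any sequences $c_k\in S^1$ and $s_k\to\infty$. By \eqref{eqn:cone}, the functions
$\eta^{c_k}(s_k+s,t)/|\bar\eta^{c_k}(s_k)|$ are bounded in~$C^1_{e^{|s|}}$. A subsequence converges locally in $C^1$ to a solution of
$(\bD+\Sigma)\zeta=0$ in that space. Because $\Sigma$ is constant, $\zeta-\bar\zeta$ solves the same equation, so it vanishes by~(L2).
This proves that $z/w\to1$ uniformly.
\end{proof}

\section{Finite energy foliations}
\label{sec:FEF}

It remains to interpolate between $\phi_1$ and $\phi_0$ without losing transversality to~$X$.

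\begin{lemma}
\label{lemma:glue}
Let $\phi_1$ be given by Lemma~\ref{lemma:twisting} or~\ref{lemma:degenerate}. There is a smooth map $\phi:M\setminus B\to S^1$ with
$X\phi>0$, homotopic to $\phi_0$, which equals $\phi_0$ outside an arbitrarily small neighborhood of $\gamma$, and near $\gamma$ equals
$\phi_1$ composed with a diffeomorphism of~$S^1$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ is twisting. Put $\rho=-\log|z|$ and $\phi=\phi_0+\chi(\rho)(\phi_1-\phi_0)$, where $\chi$ increases from
$0$ to~$1$. Since $X\rho$ is bounded, there are constants $C_1,C_2>0$ with
$$
X\phi\ge(1-\chi)X\phi_0+C_1\chi-C_2\chi' .
$$
Let $\chi$ vanish for $\rho\le\rho_0$, be $C^1$--small on $[\rho_0,\rho_0+1]$, and be positive at $\rho_0+1$. After that, let it increase
to $1$ subject to $C_2\chi'<C_1\chi$. Then $X\phi>0$.

Now suppose that $\gamma$ is not twisting. Here $\phi_1-\phi_0$ may be unbounded, and we interpolate by maxima and minima instead.
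We work on the infinite cyclic cover of $\{0<|w|\le r_0\}$ on which $\vartheta=\arg w$, $\phi_0$ and $\phi_1$ are real valued.
Call a function \emph{equivariant} if the deck transformation $\Delta$ increases it by~$2\pi$. Choose a function $\chi(|w|)$ equal to $-1$
for $|w|\le r_0/2$ and to $1$ near $|w|=r_0$, and fix $\delta>0$ so small that
\begin{equation}
\label{eqn:gain}
X(\phi_0\pm\delta\chi)>0 .
\end{equation}

\step{Step 1: averaging.}
We first change $\phi_0$ within $\{|w|<r_0/2\}$, keeping $X\phi_0>0$ and hence \eqref{eqn:gain}, so that
\begin{equation}
\label{eqn:round}
|\phi_0-g(\vartheta)|<\delta/2\qquad\text{for }|w|\le r_1,
\end{equation}
for some increasing continuous function $g$ and some $r_1<r_0/2$. We use averaging along the flow, as in Schwartzman's theory of cross
sections \cite{Schwartzman}. Let $\Phi^r$ be the flow of $\chi_0X$, where $\chi_0\ge0$ equals $1$ near $\gamma$ and is supported in
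$\{|w|<r_0/2\}$. This flow maps $X$ to a positive multiple of itself. So the average
$$
\frac1R\int_0^R\phi_0\circ\Phi^r\,dr
$$
has positive derivative along~$X$.

Both $\Phi^r$ and $\phi_0$ extend continuously to the torus of normal directions to~$\gamma$. Since $z/w\to1$, so does $\vartheta$, and by
\eqref{eqn:parabolic} the flow on this torus is $\dot t=1$, $\dot\vartheta=\sigma_0\cos^2\vartheta$. If $\sigma_0=0$, then
$\phi_0=\vartheta$ on the torus. Otherwise $\phi_0-\vartheta$ vanishes on $\{\cos\vartheta=0\}$, and orbits spend a uniformly bounded time
outside any given neighborhood of that set. In both cases the average of $\phi_0-\vartheta$ tends to zero uniformly on the torus as
$R\to\infty$. The average of $\vartheta$ there is an increasing function $g(\vartheta)$. Replacing $\phi_0$ by its average for a large $R$
gives \eqref{eqn:round}.

\step{Step 2: the position of one leaf.}
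Fix $c\in\RR$. In the cover of the punctured $w$--disk, $\{\phi_1=c\}$ is a curve parametrized by $s$ that tends to $w=0$.
By Sard's theorem it is transverse to $\{|w|=r_2\}$ for some $r_2<r_1$. For $c'$ near $c$, let $\vartheta(c')$ be the angle at the last
point where $\{\phi_1=c'\}$ meets $\{|w|=r_2\}$. This angle is continuous at $c'=c$. Put $c_0=g(\vartheta(c))$, and choose $\epsilon>0$ with
$|g(\vartheta(c\pm\epsilon))-c_0|<\delta/4$. Choose $s_3$ and $r_3$ such that
$$
\{|w|<r_3\}\subset\{s>s_3\}\subset\{|w|<r_2\}.
$$

Consider a path in $\{|w|\le r_2\}$ from $\{|w|<r_3\}$ to $\{|w|=r_2\}$. We claim that at its endpoint,
\begin{equation}
\label{eqn:sides}
\begin{aligned}
\phi_0&<c_0+\tfrac34\delta&&\text{if }\phi_1<c+\epsilon\text{ along the path,}\\
\phi_0&>c_0-\tfrac34\delta&&\text{if }\phi_1>c-\epsilon\text{ along the path.}
\end{aligned}
\end{equation}
To see this, forget the coordinate~$t$. The final arc of $\{\phi_1=c+\epsilon\}$ is properly embedded in the strip
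$\{\vartheta\in\RR,\ 0<|w|\le r_2\}$ and divides it into two parts. The set $\{s>s_3,\ \phi_1<c+\epsilon\}$ is connected, misses the arc,
and is mapped into itself by~$\Delta^{-1}$. It therefore lies in the part that meets $\{|w|=r_2\}$ in the ray
$\vartheta<\vartheta(c+\epsilon)$. A path with $\phi_1<c+\epsilon$ starts in this set and cannot cross the arc, so it ends on that ray.
The first inequality now follows from \eqref{eqn:round}, and the second is symmetric.

\step{Step 3: extending that leaf.}
Let $H:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $H'>0$ in between. The functions
$$
q=H\Bigl(\frac{\phi_1-c}{\epsilon}\Bigr),\qquad
q^\pm=H\Bigl(\frac{\phi_0\pm\delta\chi-c_0}{\delta/4}\Bigr)
$$
are nondecreasing along~$X$. We have $q^+\le q^-$ for $|w|\le r_2$, and $q^+\ge q^-$ near $|w|=r_0$.

Define $q_1$ to equal $q^+$ on those components of $\{q^+>q\}$ that meet $\{|w|\ge r_2\}$, and to equal $q$ elsewhere.
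On these components $q<1$ and $q^+>0$. By the first line of \eqref{eqn:sides}, they miss $\{|w|<r_3\}$.

Next define $q_2$ to equal $q^-$ on those components of $\{q^-<q_1\}$ that meet $\{|w|\ge r_2\}$, and to equal $q_1$ elsewhere.
For $|w|\le r_2$, the inequality $q^-<q_1$ implies $q^-<q$, and hence $q>0$ and $q^-<1$. By the second line of \eqref{eqn:sides},
these components also miss $\{|w|<r_3\}$.

The function $q_2$ is locally Lipschitz, and $Xq_2\ge0$ almost everywhere. It equals $q$ for $|w|<r_3$, and near $|w|=r_0$ it equals
$\min(\max(q,q^+),q^-)=q^-$. The locally finite sum
$$
\Lambda_c=2\pi\sum_{k\le0}q_2\circ\Delta^k+2\pi\sum_{k>0}(q_2\circ\Delta^k-1)
$$
is equivariant and nondecreasing along~$X$. Near $\gamma$ it is a smooth nondecreasing function of $\phi_1$, with positive derivative
at~$c$. Near $|w|=r_0$ it is a smooth nondecreasing function of~$\phi_0$.

\step{Step 4: combining the leaves.}
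By compactness of $S^1$, some finite average $\Lambda$ of the functions $\Lambda_c$ is, near $\gamma$, a smooth function of $\phi_1$ with
everywhere positive derivative. Let $\chi_1$ be a cutoff function that vanishes near $\gamma$ and rises to $1$ within the region where this
holds. For small $\epsilon'>0$, consider the equivariant function
$$
\Lambda'=\Lambda+\epsilon'\chi_1(\phi_0-\Lambda).
$$
Its derivative along $X$ is $(1-\epsilon'\chi_1)X\Lambda+\epsilon'\chi_1X\phi_0+\epsilon'(\phi_0-\Lambda)X\chi_1$, which has a positive
essential infimum on every compact set. The function $\Lambda'$ is already smooth near $\gamma$ and near $|w|=r_0$. On the compact region of
$M$ in between, mollify it in finitely many flow boxes and patch with a partition of unity. For a fine enough mollification, the derivative
along $X$ stays positive. Near $|w|=r_0$ the result is $g_1\circ\phi_0$ for a diffeomorphism $g_1$ of~$S^1$. Compose it with $g_1^{-1}$ and
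extend by~$\phi_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:binding}]
Apply Lemma~\ref{lemma:glue} at each component of $B$, then shift $s$ and reparametrize $c$ so that $\phi=c$ on each end. The map $\phi$ is a
submersion and is a product on the ends, so it is a fibration by Ehresmann's theorem.

For the isotopy we use a classical fact \cite{Waldhausen,LaudenbachBlank}: two fibrations over $S^1$ of a compact oriented $3$--manifold
bounded by tori are isotopic if they are homotopic as maps to~$S^1$. In each end, the torus $\{s=0\}$ meets every disk
$\{t=\text{const}\}$ transversely in a circle around $\gamma$, so it is isotopic to a torus $\{|z|=\text{const}\}$. The fact just quoted then
lets us assume that $\phi=\phi_0$ on the compact manifold bounded by these tori. On each remaining piece $T^2\times[0,\infty)$, the two
fibrations are products with respect to two collar structures, and these are isotopic by uniqueness of collars.
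\end{proof}

\begin{proof}[Proof of the main theorem]
Take $\phi$ from Proposition~\ref{prop:binding}, and then $F$, $a$ and $j$ from Proposition~\ref{prop:interior}. Let $\Theta$ be the map that
moves each point $x$ along the Reeb flow for time~$F(x)$. Since $F$ has compact support and $1+XF>0$, this is a diffeomorphism. It is the
identity near $B$, and replacing $F$ by $rF$, $r\in[0,1]$, gives an isotopy to the identity. It preserves oriented Reeb orbits and satisfies
$\Theta^*\lambda=\lambda+dF$. After pushing $\phi$, $a$ and $j$ forward by $\Theta$, we therefore have $X\phi>0$ and
$$
\lambda=-da\circ j\qquad\text{on every page.}
$$

The projection $\Pi$ identifies the tangent planes of the pages with $\xi$ and preserves~$d\lambda$. Define a compatible $J$ over
$M\setminus B$ by $J\p_a=X$ and $J\Pi=\Pi j$. For $V$ tangent to a page, we have $da(jV)=-\lambda(V)$ and $\lambda(jV)=da(V)$. Hence
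$$
J\bigl(da(V)\p_a+V\bigr)=da(V)X-\lambda(V)\p_a+\Pi jV=da(jV)\p_a+jV ,
$$
so the graph of $a+\sigma$ over each page is $J$--holomorphic.

Near a binding orbit, $a$ differs from $T_\gamma s$ by a constant. Since a potential determines $j$, our $J$ agrees there with the almost
complex structure of the holomorphic end. It thus extends smoothly over $\RR\times B$. On that end each curve converges with all derivatives to
the cylinder over $\gamma$ as $a\to+\infty$, and $j$ converges to the standard complex structure in the coordinates $(s,t)$. So the end is
conformally a punctured disk, and the puncture is positive with asymptotic orbit~$\gamma$. By Stokes' theorem, the energy of each curve is
at most $\sum_{\gamma\subset B}T_\gamma$.
\end{proof}

\end{document}
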